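\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ME}{\mathcal{ME}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title[Focusing NLS at and above the threshold]{Solutions at and above the threshold for the focusing Schr\"odinger equation, without symmetry or decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Duyckaerts and Roudenko classified the $H^1$ solutions of the focusing 3d cubic NLS equation with $M[u]E[u]=M[Q]E[Q]$, assuming in the blow-up case that the data are radial or of finite variance. We first remove this assumption. We then cross the threshold: every $H^1$ solution whose mass-energy is at most slightly larger than that of $Q$ scatters, blows up in finite time, or is trapped near the ground states. This trichotomy, and the one-pass theorem behind it, were proved by Nakanishi and Schlag for radial solutions. Our results hold in every dimension, for all powers with critical index $0<s_c\leq 1/2$. The main step is to show that the error in a virial inequality recently introduced by Yang can be made small relative to the distance to the ground state.
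\end{abstract}

\maketitle

\section{Introduction}

We study the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
i\partial_t u+\Delta u+|u|^{p-1}u=0,\qquad u(0)=u_0\in H^1(\RR^d),
\end{equation}
where $d\geq 1$ and the critical index $s_c=\frac d2-\frac{2}{p-1}$ satisfies
\begin{equation}\label{range}
0<s_c\leq \tfrac12 .
\end{equation}
This means $1+\frac4d<p\leq 1+\frac4{d-1}$ if $d\geq2$, and $p>5$ if $d=1$. We assume \eqref{range} throughout. The model case is the 3d cubic equation, $d=p=3$.

Let $(T_-,T_+)$ be the maximal interval of existence. If $T_+$ is finite, then $\|\nabla u(t)\|_2\to\infty$ as $t\to T_+$, and we say that $u$ \emph{blows up} forward in time. We say that $u$ \emph{scatters} forward in time if $T_+=+\infty$ and $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to+\infty$. The mass, energy and momentum
$$
M[u]=\int|u|^2,\qquad E[u]=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1},\qquad P[u]=\im\int\bar u\nabla u
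$$
are conserved. The \emph{symmetries} of \eqref{NLS} are the scaling $\lambda^{2/(p-1)}u(\lambda x,\lambda^2t)$, the translations in space and time, the phase rotations and the time reversal $\bar u(x,-t)$.

Let $Q$ be the positive radial $H^1$ solution of $-Q+\Delta Q+Q^p=0$. With $\sigma=(1-s_c)/s_c$, the ratios
$$
\ME[u]=\frac{M[u]^\sigma E[u]}{M[Q]^\sigma E[Q]},\qquad
\GG[u_0]=\frac{\|u_0\|_2^\sigma\|\nabla u_0\|_2}{\|Q\|_2^\sigma\|\nabla Q\|_2}
$$
are scale invariant.

Below the threshold, that is when $\ME[u]<1$, the solution scatters if $\GG[u_0]<1$ \cite{HR08,DHR,FXC}. If $\GG[u_0]>1$, virial arguments going back to \cite{Gl,OT} give blow-up for data of finite variance, and for radial data when $d\geq2$. For general data, Holmer and Roudenko \cite{HR10} showed that $u$ is unbounded in $H^1$ (for $d=p=3$) and conjectured blow-up in finite time. Yang \cite{Ya} recently proved this conjecture, and Liu and Yang \cite{LY} extended his result to the range \eqref{range} with $d\geq 2$. Their lifespan bounds degenerate as $\ME[u]\to1$.

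The threshold $\ME[u]=1$ was analyzed by Duyckaerts and Roudenko \cite{DR10} for $d=p=3$, and by Campos, Farah and Roudenko \cite{CFR} in general. They constructed two solutions $Q^\pm$, with the mass and energy of $Q$, which approach $e^{it}Q$ exponentially in $H^1$ as $t\to+\infty$. Backward in time, $Q^-$ scatters and $Q^+$ blows up. Parts (a)--(c) below are their classification, and part (d) is due to Gustafson and Inui.

\begin{theo}[\cite{DR10,CFR,GI}]\label{T:known}
Let $u$ be a solution of \eqref{NLS} with $\ME[u]=1$.
\begin{enumerate}
\item[(a)] If $\GG[u_0]<1$, then $u$ scatters in both time directions, or $u=Q^-$ up to the symmetries.
\item[(b)] If $\GG[u_0]=1$, then $u=e^{it}Q$ up to the symmetries.
\item[(c)] If $\GG[u_0]>1$, and if $|x|u_0\in L^2$ or $u_0$ is radial with $d\geq2$, then $u$ blows up in both time directions, or $u=Q^+$ up to the symmetries.
\item[(d)] If $\GG[u_0]>1$, $T_+=+\infty$ and $\sup_{t\geq0}\|u(t)\|_{H^1}<\infty$, then $u=Q^+$ up to the symmetries.
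\end{enumerate}
\end{theo}

This leaves open the existence of threshold solutions that are global and unbounded. Our first result excludes them, and completes the classification in $H^1$.

\begin{theo}\label{T:threshold}
Let $u$ be any $H^1$ solution of \eqref{NLS} with $\ME[u]=1$ and $\GG[u_0]>1$. Then $u$ blows up in finite time in both directions, or $u=Q^+$ up to the symmetries.
\end{theo}

We next go above the threshold. For $0\leq\eps\leq 1$, let
$$
\HH_\eps=\left\{f\in H^1:\ M[f]=M[Q],\ E[f]\leq E[Q]+\eps^2\right\}.
$$
This set is invariant under the flow, and every nonzero solution with $\ME[u]\leq1+\eps^2/E[Q]$ can be rescaled so as to belong to it. Set
$$
D(f)=\inf_{\theta\in\RR,\,y\in\RR^d}\big\|f-e^{i\theta}Q(\cdot-y)\big\|_{H^1},\qquad
\delta(f)=\|\nabla f\|_2^2-\|\nabla Q\|_2^2 .
$$

\begin{theo}\label{T:trichotomy}
There exist $\eps_0,C>0$ such that, if $0\leq\eps\leq\eps_0$ and $u_0\in\HH_\eps$, exactly one of the following holds:
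\begin{enumerate}
\item[(a)] $u$ scatters forward in time;
\item[(b)] $T_+<+\infty$;
\item[(c)] $u$ is \emph{trapped}: $T_+=+\infty$ and $\limsup_{t\to+\infty}D(u(t))\leq C\eps$.
\end{enumerate}
The same is true backward in time. If $\eps>0$, all nine combinations of a backward and a forward behavior occur in $\HH_\eps$.
\end{theo}

In particular, global solutions in $\HH_{\eps_0}$ are bounded in $H^1$. The order $\eps$ in (c) is optimal, as the traveling waves with data $e^{ix\cdot\xi}Q$, $|\xi|\approx\eps$, show. Theorem \ref{T:trichotomy} rests on the fact that a solution which leaves the ground states cannot come back.

\begin{theo}[One pass]\label{T:onepass}
There exist $A,C_*\geq1$ and $R_*>0$ with the following property. Let $0<R\leq R_*$, $A\eps\leq R$, $u_0\in\HH_\eps$, and assume $D(u(t_1))\leq R$ for some $t_1$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $T_+=+\infty$ and $D(u(t))\leq C_*R$ for all $t\geq t_1$.
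\item[(b)] There is $t_2\in[t_1,T_+)$ such that $D(u(t))\leq C_*R$ on $[t_1,t_2]$ and $D(u(t))>R$ on $(t_2,T_+)$. On the latter interval $\delta(u(t))$ does not vanish. If it is positive, then $T_+<+\infty$. If it is negative, then $u$ scatters forward in time.
\end{enumerate}
\end{theo}

For radial solutions of the 3d cubic equation, results of this form are due to Nakanishi and Schlag \cite{NS}, who introduced the one-pass method. They also treated nonradial solutions of the Klein--Gordon equation \cite{NSKG}, where the speed of propagation is finite. To our knowledge, no such result was available for nonradial solutions of \eqref{NLS}. When $d=p=3$, a theorem of Beceanu \cite{Be} describes the trapped solutions, and we obtain the asymptotics of all global solutions in $\HH_{\eps_0}$.

\begin{coro}\label{C:resolution}
Let $d=p=3$ and let $\eps_0$ be small enough. If $u_0\in\HH_{\eps_0}$ and $T_+=+\infty$, then either $u$ scatters forward in time, or
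$$
u(t)=e^{i(\vartheta(t)+\xi(t)\cdot x)}\lambda(t)\,Q\big(\lambda(t)(x-y(t))\big)+e^{it\Delta}\phi+o(1)\quad\text{in }\dot H^{1/2}
$$
as $t\to+\infty$, where $\phi\in \dot H^{1/2}$, $\xi(t)$ has a limit and $\lambda(t)$ has a positive limit.
\end{coro}

\begin{remark*}
Applying Theorems \ref{T:threshold}--\ref{T:onepass} to the Galilean transform of $u$ with zero momentum, one may replace $E[u]$ by $E[u]-|P[u]|^2/(2M[u])$ in the energy condition. The other quantities are then computed on the transformed solution.
\end{remark*}

\begin{remark*}
We expect the same theorems for $1/2<s_c<1$, but we do not prove them. In that range, finite time blow-up for general $H^1$ data appears to be open even at negative energy. The restriction $s_c\leq1/2$ is used only in the estimate \eqref{slice}. The constants $\eps_0$ and $R_*$ are obtained by compactness and are not explicit.
\end{remark*}

Let us describe the proof. Yang \cite{Ya} builds a bounded virial weight from the one-dimensional marginals of $|u(t)|^2$, in such a way that its time dependence contributes with a favorable sign. We use his weight, in the $H^1$ setting of \cite{LY}. The error in these works is a small multiple of $\|\nabla u\|_2^2$. This is of no use near $e^{it}Q$, where the main term of the virial identity vanishes. We prove that, for one fixed choice of the parameters, the error is at most a small multiple of $D(u)+D(u)^2$ on the whole sphere $M[u]=M[Q]$ (Lemma \ref{L:error}). As in \cite{DM09,DR10}, we subtract from the error its value at $Q$, which is zero. Here, however, the weight depends on $u$, and its second derivative is small only in a weighted $L^2$ norm. The point is that this norm involves a maximal function of the marginal, which decays much more slowly than $Q$. We obtain a single monotone quantity which controls the solution from the moment it leaves $Q$ until it blows up.

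On the scattering side we use no global virial identity. We show instead that solutions ejected from smaller and smaller neighborhoods of $Q$ converge strongly in $H^1$ to a threshold solution, which Theorem \ref{T:known}(a) identifies. The use of a threshold classification to study nearby energies is in the spirit of \cite{DM09b}.

Section \ref{S:prelim} collects known facts on $Q$ and on the Cauchy problem. Section \ref{S:modulation} describes the dynamics near the ground states, and Section \ref{S:virial} contains the virial inequality. Sections \ref{S:plus} and \ref{S:minus} treat the solutions ejected with $\delta>0$ and $\delta<0$, respectively. The main results are proved in Section \ref{S:proofs}. The appendix gives a complete proof of the properties of Yang's weight that we need.

\subsection*{Notation}
We write $\|\cdot\|_r$ for the $L^r$ norm, $\|f\|_{H^1}^2=\|f\|_2^2+\|\nabla f\|_2^2$ and $\langle f,g\rangle=\re\int f\bar g$. Along a solution, $D(t)$ and $\delta(t)$ stand for $D(u(t))$ and $\delta(u(t))$. Unless stated otherwise, the positive constants $c,C$ depend only on $d$ and $p$. Numbered constants are fixed once chosen. We set
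$$
\gamma=\frac{2(p-1)}{p+1},\qquad \nu=d(p-1)-4>0 .
$$

\section{Preliminaries}\label{S:prelim}

\subsection{The ground state}
We refer to \cite{Ca,Kw,Li,We83} for the following facts. The function $Q$ is smooth and decays exponentially, together with its derivatives. The virial functional
$$
K(f)=4\|\nabla f\|_2^2-d\gamma\|f\|_{p+1}^{p+1}
$$
vanishes at $Q$. Expressing $\|f\|_{p+1}^{p+1}$ through the energy, we get
\begin{equation}\label{K}
K(f)=2d(p-1)\big(E[f]-E[Q]\big)-\nu\,\delta(f).
\end{equation}
The sharp Gagliardo--Nirenberg inequality reads, for $M[f]=M[Q]$,
\begin{equation}\label{GN}
\frac{\|f\|_{p+1}^{p+1}}{\|Q\|_{p+1}^{p+1}}\leq\left(\frac{\|\nabla f\|_2}{\|\nabla Q\|_2}\right)^{d(p-1)/2}.
\end{equation}
If $M[f_n]=M[Q]$, $\delta(f_n)\to0$ and $\|f_n\|_{p+1}\to\|Q\|_{p+1}$, then $D(f_n)\to0$, by concentration-compactness and the uniqueness of $Q$. With \eqref{GN} and the definition of the energy, this gives
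\begin{equation}\label{CC}
f_n\in\HH_{\eps_n},\quad \eps_n+|\delta(f_n)|\to0\quad\Longrightarrow\quad D(f_n)\to0 .
\end{equation}

\subsection{The Cauchy problem}\label{SS:CP}
Solutions depend continuously in $H^1$ on their data, on compact subintervals of the interval of existence. They are unique in $L^\infty(I;H^1)$; see \cite[Chapter 4]{Ca}. A solution that scatters satisfies $\|u(t)\|_{p+1}\to0$ in the corresponding time direction.

Let $q=\frac{2(p-1)(p+1)}{4-(d-2)(p-1)}$ and $S=L^q((0,\infty);L^{p+1})$. The Strichartz and Sobolev inequalities give $\|e^{it\Delta}f\|_S\leq C\|f\|_{H^1}$. The small data theory \cite{CW,FXC} states that for each $B>0$ there is $\eta_B>0$ such that, if $\|u_0\|_{H^1}\leq B$ and $\|e^{it\Delta}u_0\|_S\leq\eta_B$, then $u$ scatters forward in time and $\|u\|_S\leq C\eta_B$.

\begin{lemma}\label{L:stability}
Let $v$ and $u_n$ be solutions of \eqref{NLS}. Assume that $v$ scatters forward in time and that $u_n(0)\to v(0)$ in $H^1$. Then, for large $n$, $u_n$ scatters forward in time and $\|u_n\|_S$ is bounded independently of $n$.
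\end{lemma}

\begin{proof}
Let $B=1+\sup_{t\geq0}\|v(t)\|_{H^1}$. Since $v$ scatters, $\|e^{it\Delta}v(T)\|_S\leq\eta_B/2$ for some large $T$. As $u_n\to v$ in $C([0,T];H^1)$, the small data theory applies to $u_n(T)$ for large $n$.
\end{proof}

We also use a scattering criterion which requires no condition on the energy.

\begin{prop}[{\cite[Section 3]{DR15}}]\label{P:criterion}
Let $u$ be a solution of \eqref{NLS} with $M[u]=M[Q]$, $T_+=+\infty$ and $\limsup_{t\to+\infty}\|u(t)\|_{p+1}<\|Q\|_{p+1}$. Then $u$ scatters forward in time.
\end{prop}

\subsection{The linearized operators}
Let
$$
L_+=-\Delta+1-pQ^{p-1},\qquad L_-=-\Delta+1-Q^{p-1}.
$$
Both have essential spectrum $[1,\infty)$. The operator $L_-$ is nonnegative, with kernel $\RR Q$. The operator $L_+$ has exactly one negative eigenvalue, which is simple, and its kernel is spanned by the $\partial_jQ$; see \cite{We85,Kw,CGNT}. With $\Lambda Q=x\cdot\nabla Q+\frac d2Q$, the equation of $Q$ and its scaling give
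\begin{equation}\label{Lplus}
L_+Q=-(p-1)Q^p,\qquad L_+\Lambda Q=-2Q-s_c(p-1)Q^p,\qquad\langle Q,\Lambda Q\rangle=0 .
\end{equation}

\begin{lemma}\label{L:coercive}
Let $h=h_1+ih_2\in H^1$, with $h_1,h_2$ real, satisfy
\begin{equation}\label{ortho}
\langle h_2,Q\rangle=\langle h_1,\partial_jQ\rangle=0,\qquad 1\leq j\leq d .
\end{equation}
Then $\langle L_+h_1,h_1\rangle+\langle L_-h_2,h_2\rangle\geq c\|h\|_{H^1}^2-C\langle h_1,Q^p\rangle^2$.
\end{lemma}

\begin{proof}
The bound for $h_2$ follows from the spectral gap of $L_-$. By \eqref{Lplus}, the quadratic form of $L_+$ is negative at $Q$, and $\{Q^p\}^\perp$ is the orthogonal complement of $Q$ for this form. Since there is only one negative direction, the form is nonnegative on $\{Q^p\}^\perp$. An element of $\{Q^p\}^\perp$ at which it vanishes is orthogonal, for the form, to $\{Q^p\}^\perp$ and to $Q$, and so lies in $\ker L_+$. Thus the form is positive definite on $\{Q^p,\partial_1Q,\dots,\partial_dQ\}^\perp$. Being a compact perturbation of the squared $H^1$ norm, it is coercive there. It remains to write $h_1=\alpha Q+g$ with $\alpha=\langle h_1,Q^p\rangle/\|Q\|_{p+1}^{p+1}$, so that $g$ belongs to this subspace.
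\end{proof}

\section{Modulation}\label{S:modulation}

By the implicit function theorem (see \cite[Section 4]{DR10}), there is $D_1>0$ such that every $f$ with $D(f)<D_1$ can be written
\begin{equation}\label{decomp}
f=e^{i\theta}(Q+h)(\cdot-y),\qquad D(f)\leq\|h\|_{H^1}\leq CD(f),
\end{equation}
where $h$ satisfies \eqref{ortho}. Along a solution, $\theta$ and $y$ are $C^1$ functions of time. Let
$$
Y=\langle h_1,Q^p\rangle,\qquad Z=\langle h_2,\Lambda Q\rangle .
$$
If $M[f]=M[Q]$, then, using $-\Delta Q=Q^p-Q$ for the second identity,
\begin{equation}\label{massY}
2\langle h_1,Q\rangle=-\|h\|_2^2,\qquad \delta(f)=2Y+\|h\|_{H^1}^2 .
\end{equation}

\begin{lemma}\label{L:variational}
There is $C_0\geq1$ such that, for all $f\in\HH_\eps$,
\begin{equation}\label{var1}
D(f)+D(f)^2\leq C_0\big(|\delta(f)|+\eps\big).
\end{equation}
Moreover, after decreasing $D_1$, we have $\|h\|_{H^1}\leq C_0(|Y|+\eps)$ if $D(f)<D_1$.
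\end{lemma}

\begin{proof}
The functional $E+\frac12M$ is $C^2$ on $H^1$, and $Q$ is a critical point. If $D(f)<D_1$ and $D_1$ is small, Taylor's formula and Lemma \ref{L:coercive} give
$$
\eps^2\geq\tfrac12\langle L_+h_1,h_1\rangle+\tfrac12\langle L_-h_2,h_2\rangle+o(\|h\|_{H^1}^2)\geq c\|h\|_{H^1}^2-CY^2 .
$$
This is the second assertion, and with \eqref{massY} it implies \eqref{var1} for such $f$. If $D(f)\geq D_1$, then $|\delta(f)|+\eps\geq c$ by \eqref{CC}, while $D(f)+D(f)^2\leq C(1+|\delta(f)|)$. Thus \eqref{var1} holds in this case too.
\end{proof}

We now fix $A$ such that
\begin{equation}\label{defA}
A\geq2C_0,\qquad \frac{2d(p-1)}{A^2}\leq\frac{\nu}{8C_0}.
\end{equation}
Given $\eps$, we call $f\in\HH_\eps$ \emph{exterior} if $D(f)\geq A\eps$ and $D(f)>0$. By Lemma \ref{L:variational},
\begin{equation}\label{exterior}
f\text{ exterior}\quad\Longrightarrow\quad |\delta(f)|\geq\frac{D(f)+D(f)^2}{2C_0}>0 .
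\end{equation}
Hence $\delta(t)$ keeps its sign on any time interval on which $u(t)$ is exterior.

\begin{lemma}\label{L:local}
There exist $D_0\in(0,D_1)$ and $C_1\geq1$ with the following property. Let $u_0\in\HH_\eps$, and assume that $u(t)$ is exterior and $D(t)\leq D_0$ for $t\in[a,b]$. Then $|y'|\leq C_1D$ on $[a,b]$, and
\begin{gather}
\label{loc1}
D(t)\leq C_1\Big(D(a)+\int_a^tD(s)\,ds\Big),\qquad a\leq t\leq b,\\
\label{loc2}
\int_a^bD(s)\,ds\leq C_1\big(D(a)+D(b)\big).
\end{gather}
\end{lemma}

\begin{proof}
Write $u(t)=e^{i(t+\theta(t))}(Q+h(t))(\cdot-y(t))$ as in \eqref{decomp}. In $H^{-1}$,
\begin{align*}
\partial_th_1&=L_-h_2+\theta'h_2+y'\cdot\nabla(Q+h_1)-\im N(h),\\
\partial_th_2&=-L_+h_1-\theta'(Q+h_1)+y'\cdot\nabla h_2+\re N(h),
\end{align*}
where $N(h)=|Q+h|^{p-1}(Q+h)-Q^p-pQ^{p-1}h_1-iQ^{p-1}h_2$ satisfies
$$
\|N(h)\|_{H^{-1}}\leq C\|N(h)\|_{(p+1)/p}\leq CD^{\min(p,2)} .
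$$
Pairing the first equation with $\partial_jQ$ and the second with $Q$, and using \eqref{ortho}, we obtain $|\theta'|+|y'|\leq CD+CD(|\theta'|+|y'|)$. Thus $|\theta'|+|y'|\leq CD$ if $D_0$ is small. Next, pair the first equation with $Q^p$ and the second with $\Lambda Q$. By \eqref{Lplus} and \eqref{massY},
$$
|Y'|\leq CD,\qquad Z'=s_c(p-1)Y+O\big(D^{\min(p,2)}\big).
$$
Since $u(t)$ is exterior, Lemma \ref{L:variational} gives $D\leq 2C_0|Y|\leq CD$. The bound on $Y'$ then yields \eqref{loc1}. Moreover $Y$ has a constant sign on $[a,b]$, and $\operatorname{sgn}(Y)Z'\geq cD$ if $D_0$ is small. Integrating, and using $|Z|\leq CD$, we get \eqref{loc2}.
\end{proof}

Let $0<R<D_0$ and $A\eps\leq R$. We say that a solution in $\HH_\eps$ is \emph{ejected from radius $R$ on $[a,b]$} if
\begin{equation}\label{ejected}
D(a)=R,\qquad D(b)=D_0,\qquad R\leq D(t)\leq D_0\ \text{ for } t\in[a,b].
\end{equation}
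Lemma \ref{L:local} applies on such an interval.

\section{A virial inequality adapted to the ground state}\label{S:virial}

This section is devoted to the following statement.

\begin{prop}\label{P:virial}
There exist a real-valued functional $\II$ on $\{f\in H^1:M[f]=M[Q]\}$ and constants $c_2,C_2>0$ such that
\begin{equation}\label{Ibound}
|\II(f)|\leq C_2D(f),
\end{equation}
and such that the following holds for every solution with $u_0\in\HH_\eps$. The function $\II(t)=\II(u(t))$ is continuous, and if $u(t)$ is exterior with $\delta(t)>0$ for $t\in[a,b]$, then
\begin{equation}\label{Imono}
\II(b)-\II(a)\leq-c_2\int_a^b\big(D(t)+D(t)^2\big)\,dt .
\end{equation}
\end{prop}

Note that $\II$, $c_2$ and $C_2$ do not depend on $\eps$.

\subsection{The weight}
Let $\rho\geq0$ be a nonzero function on $\RR$ with $\sqrt\rho\in H^1(\RR)$. Define
\begin{gather*}
m(z)=\int_{-\infty}^z\rho,\qquad U_r(z)=2\int_0^1(1-s)\rho(z+rs)\,ds,\\
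\rho^*(z)=\sup_{r\in\RR}U_r(z)\geq\rho(z).
\end{gather*}
For $\lambda>0$, let $w_\lambda=1$ on $\{\rho^*>\lambda\}$ and $w_\lambda=\rho/\lambda$ elsewhere. Given parameters $\kappa\in(0,1)$ and $L\geq1$, set $\kappa_0=\kappa e^{-L}$ and
\begin{equation}\label{defX}
w=\frac1L\int_{\kappa_0}^{\kappa}w_\lambda\,\frac{d\lambda}{\lambda},\qquad X(z)=\int_{-\infty}^zw .
\end{equation}
This construction and the next lemma are due to Yang \cite{Ya} and Liu and Yang \cite{LY}. A proof is given in Appendix \ref{A:weight}.

\begin{lemma}\label{L:weight}
\begin{enumerate}
\item[(a)] We have $0\leq w\leq1$, $w=1$ on $\{\rho\geq\kappa\}$, and $0\leq X\leq\|\rho\|_1/\kappa_0$.
\item[(b)] We have $w'\in L^2$ and, with an absolute constant $C$,
$$
\big\|\sqrt{\rho^*}\,w'\big\|_2\leq\frac CL\big\|(\sqrt\rho)'\big\|_2 .
$$
\item[(c)] Let $\tilde m,\tilde X$ be associated to another density $\tilde\rho$, with the same parameters. If $\tilde m-m\in L^2$, then
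$$
\|\tilde X-X\|_2\leq\kappa_0^{-1}\|\tilde m-m\|_2,\qquad\int(\tilde X-X)(\tilde m-m)\geq0 .
$$
\end{enumerate}
\end{lemma}

Fix $k\in\{1,\dots,d\}$ and write $x=(z,x')$ with $z=x_k$. For $f\in H^1(\RR^d)$, let
$$
\rho_f(z)=\int|f(z,x')|^2\,dx',\qquad j_f(z)=2\im\int\bar f\,\partial_zf\,dx',
$$
with no integration if $d=1$. Viewing $f$ as an element of $H^1(\RR;L^2_{x'})$, we see that $\sqrt{\rho_f}\in H^1(\RR)$,
\begin{equation}\label{marginal}
\big\|(\sqrt{\rho_f})'\big\|_2\leq\|\partial_zf\|_2,\qquad \big\|\sqrt{\rho_f}\big\|_\infty\leq\|f\|_{H^1},
\end{equation}
and that $f\mapsto j_f$ and $f\mapsto\rho_f'$ are continuous from $H^1$ to $L^1\cap L^2$. Let $w_f$ and $X_f$ be given by \eqref{defX} with $\rho=\rho_f$, and define
$$
\II_k(f)=\int X_f\,j_f\,dz,\qquad \II=\sum_{k=1}^d\II_k .
$$
These quantities are invariant under translations and phase rotations of $f$. The parameters $\kappa$ and $L$ will be fixed in \S\ref{SS:endvirial}.

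\subsection{Time derivative}
Let $X\in W^{1,\infty}(\RR)$ be independent of time, with $X''\in L^2$. For any solution $u$,
\begin{equation}\label{virialid}
\frac d{dt}\int X\,j_{u(t)}\,dz=\VV_X(u(t)),
\end{equation}
where
$$
\VV_X(f)=\int X'\big(4|\partial_zf|^2-\gamma|f|^{p+1}\big)\,dx+\int X''\rho_f'\,dz .
$$
When $X$ is smooth with bounded derivatives, this is the usual localized virial identity, after one integration by parts in the last term. The general case follows by mollifying $X$ in the time-integrated identity. We split
$$
\VV_X(f)=4\|\partial_zf\|_2^2-\gamma\|f\|_{p+1}^{p+1}+\EE_{X'}(f),
$$
with
\begin{equation}\label{defE}
\EE_w(f)=-\int(1-w)\big(4|\partial_zf|^2-\gamma|f|^{p+1}\big)\,dx+\int w'\rho_f'\,dz .
\end{equation}
Apply \eqref{virialid} to $e^{it}Q$, for which $j=0$. Since $Q$ is radial and $K(Q)=0$, we have $4\|\partial_zQ\|_2^2=\gamma\|Q\|_{p+1}^{p+1}$. Therefore
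\begin{equation}\label{EQ}
\EE_{X'}(Q)=0\quad\text{for every $X$ as above.}
\end{equation}

\begin{lemma}\label{L:dini}
For any nonzero solution $u$, the function $t\mapsto\II_k(u(t))$ is continuous, and for every $t$
$$
\limsup_{s\to0^+}\frac{\II_k(u(t+s))-\II_k(u(t))}{s}\leq\VV_{X_{u(t)}}(u(t)).
$$
\end{lemma}

\begin{proof}
Write $m(t),j(t),X(t)$ for the functions associated to $u(t)$. The local conservation of mass gives $m(t+s)-m(t)=-\int_t^{t+s}j(\tau)\,d\tau$. Since $j$ is continuous with values in $L^2$, we have in $L^2$, as $s\to0$,
$$
j(t+s)=-\frac{m(t+s)-m(t)}{s}+o(1).
$$
By Lemma \ref{L:weight}(c), $\|X(t+s)-X(t)\|_2=O(|s|)$. Now
\begin{multline*}
\II_k(u(t+s))-\II_k(u(t))\\
=\int X(t)\big(j(t+s)-j(t)\big)+\int\big(X(t+s)-X(t)\big)j(t+s).
\end{multline*}
Both terms tend to $0$ with $s$. By \eqref{virialid}, applied with the frozen weight $X(t)$, the first one is $s\VV_{X(t)}(u(t))+o(s)$. For $s>0$, the second one is at most $o(s)$, by the sign condition in Lemma \ref{L:weight}(c).
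\end{proof}

\subsection{The error term}
The following lemma is the key estimate of the paper.

\begin{lemma}\label{L:error}
For every $\eta>0$ there exist $\kappa$ and $L$ such that, for all $f\in H^1$ with $M[f]=M[Q]$,
$$
\EE_{w_f}(f)\leq\eta\big(D(f)+D(f)^2\big).
$$
\end{lemma}

\begin{proof}
We write $w=w_f$, $\rho=\rho_f$ and $D=D(f)$. In this proof, the constants $c,C$ are independent of $\kappa$ and $L$.

\medskip
\noindent\emph{Step 1. A bound valid for all $f$.} This step is as in \cite{Ya,LY}. Let $\beta=(d-1)(p-1)/4$. By \eqref{range}, $\beta\leq1$. If $d\geq2$, the Gagliardo--Nirenberg inequality in the variable $x'$ gives, for almost every $z$,
$$
\int|f|^{p+1}dx'\leq C\rho^{\frac{p-1}2}\rho^{1-\beta}\Big(\int|\nabla_{x'}f|^2dx'\Big)^\beta\leq C\rho^{\frac{p-1}2}\int\big(|f|^2+|\nabla f|^2\big)dx' .
$$
If $d=1$, then simply $|f|^{p+1}=\rho^{(p-1)/2}|f|^2$. Since $\rho<\kappa$ wherever $w<1$,
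\begin{equation}\label{slice}
\int(1-w)|f|^{p+1}\,dx\leq C\kappa^{\frac{p-1}2}\|f\|_{H^1}^2 .
\end{equation}
By Lemma \ref{L:weight}(b) and \eqref{marginal},
$$
\Big|\int w'\rho'\Big|\leq2\big\|\sqrt\rho\,w'\big\|_2\big\|(\sqrt\rho)'\big\|_2\leq\frac CL\|f\|_{H^1}^2 .
$$
The kinetic term in \eqref{defE} is nonpositive. Hence
\begin{equation}\label{rough}
\EE_w(f)\leq C\big(\kappa^{\frac{p-1}2}+L^{-1}\big)(1+D^2).
\end{equation}

\medskip
\noindent\emph{Step 2. Near $Q$: the local terms.} Assume that $D$ is small. After a translation and a phase rotation, $f=Q+h$ with $\|h\|_{H^1}\leq2D$. We keep the weight $w=w_f$ fixed and apply \eqref{EQ} to it. This gives $\EE_w(f)=\EE_w(f)-\EE_w(Q)=\EE^1+\EE^2$, where
\begin{align*}
\EE^1&=-\int(1-w)\Big(4\big(|\partial_zf|^2-|\partial_zQ|^2\big)-\gamma\big(|f|^{p+1}-Q^{p+1}\big)\Big)dx,\\
\EE^2&=\int w'\,(\rho-\rho_Q)'\,dz .
\end{align*}
For $\ell\geq1$, let $c_\ell=\min_{|z|\leq\ell}\sqrt{\rho_Q(z)}>0$. Wherever $w<1$, the triangle inequality in $L^2_{x'}$ and \eqref{marginal} give
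$$
\sqrt{\rho_Q}\leq\sqrt\rho+\sqrt{\rho_h}\leq\sqrt\kappa+2D .
$$
Thus, if
\begin{equation}\label{cell}
\sqrt\kappa+2D<c_\ell,
\end{equation}
then $w=1$ on $[-\ell,\ell]$, and
\begin{equation}\label{E1}
\begin{aligned}
|\EE^1|&\leq C\int_{|z|>\ell}\Big(|\nabla Q||\nabla h|+|\nabla h|^2+Q^p|h|+|h|^{p+1}\Big)dx\\
&\leq C\big(e^{-c\ell}+D\big)D,
\end{aligned}
\end{equation}
with constants independent of $\ell$.

\medskip
\noindent\emph{Step 3. Near $Q$: the derivative term.} We have
$$
(\rho-\rho_Q)'=2\re\int\big(\bar f\,\partial_zh+\bar h\,\partial_zQ\big)\,dx',
$$
and consequently
\begin{equation}\label{rhodiff}
|(\rho-\rho_Q)'|\leq2\sqrt{\rho}\,\|\partial_zh(z,\cdot)\|_{L^2_{x'}}+2\|\partial_zQ(z,\cdot)\|_{L^2_{x'}}\|h(z,\cdot)\|_{L^2_{x'}} .
\end{equation}
The density $\rho$ may vanish, so it does not control the factor $\partial_zQ$. The maximal function $\rho^*$ does. Indeed, $\int_{-1}^1\rho\geq c$ because $D$ is small. Take $r=2(1+|z|)$. Since $2(1-s)\geq1$ for $s\leq\frac12$, and $[z-\frac r2,z+\frac r2]\supset[-1,1]$,
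$$
2\rho^*(z)\geq U_r(z)+U_{-r}(z)\geq\frac1r\int_{z-r/2}^{z+r/2}\rho\geq\frac{c}{1+|z|}.
$$
By the exponential decay of $\nabla Q$, it follows that $\|\partial_zQ(z,\cdot)\|_{L^2_{x'}}\leq C\sqrt{\rho^*(z)}$ for all $z$. Inserting this and $\rho\leq\rho^*$ in \eqref{rhodiff}, and using Lemma \ref{L:weight}(b), we get
\begin{equation}\label{E2}
|\EE^2|\leq C\big\|\sqrt{\rho^*}\,w'\big\|_2\,\|h\|_{H^1}\leq\frac CL\,D .
\end{equation}

\medskip
\noindent\emph{Step 4. Choice of the parameters.} With the constants of \eqref{E1}, first choose $\ell$ such that $Ce^{-c\ell}\leq\eta/3$. Then choose $D_2>0$ so small that Steps 2 and 3 apply for $D\leq D_2$, that $CD_2\leq\eta/3$, and that $2D_2<c_\ell/2$. If $\sqrt\kappa<c_\ell/2$ and $L$ is large, then \eqref{cell}, \eqref{E1} and \eqref{E2} give $\EE_w(f)\leq\eta D$ whenever $D\leq D_2$.

The number $D_2$ does not depend on $\kappa$ or $L$. For $D\geq D_2$ we have $1+D^2\leq(1+D_2^{-1})(D+D^2)$. Decreasing $\kappa$ and increasing $L$, we conclude in this case by \eqref{rough}.
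\end{proof}

\subsection{Proof of Proposition \ref{P:virial}}\label{SS:endvirial}
Fix $\kappa$ and $L$ by Lemma \ref{L:error}, with $\eta=\nu/(8dC_0)$. To prove \eqref{Ibound}, we may assume $f=Q+h$ with $\|h\|_{H^1}\leq2D(f)$, where now $D(f)$ need not be small. Since $Q$ is real,
$$
j_f=2\im\int\big(\bar f\,\partial_zh+\bar h\,\partial_zQ\big)dx',\qquad \|j_f\|_1\leq2\big(\|Q\|_2+\|\nabla Q\|_2\big)\|h\|_{H^1}.
$$
As $0\leq X_f\leq M[Q]/\kappa_0$, we obtain \eqref{Ibound}.

Summing over $k$ in Lemmas \ref{L:dini} and \ref{L:error}, we see that $\II(t)$ is continuous and that its upper right Dini derivative is at most
$$
K(u(t))+\frac{\nu}{8C_0}\big(D+D^2\big).
$$
If $u(t)$ is exterior and $\delta(t)>0$, then \eqref{K}, \eqref{defA} and \eqref{exterior} give
$$
K(u(t))\leq2d(p-1)\eps^2-\nu\delta(t)\leq\frac{\nu}{8C_0}D^2-\frac\nu{2C_0}\big(D+D^2\big).
$$
The Dini derivative is therefore at most $-c_2(D+D^2)$, with $c_2=\nu/(4C_0)$. Since $\II(t)$ and $D(t)$ are continuous, \eqref{Imono} follows. \qed

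\section{Ejection in the case $\|\nabla u\|_2>\|\nabla Q\|_2$}\label{S:plus}

\begin{prop}\label{P:plus}
There is $R_1\in(0,D_0)$ with the following property. If a solution $u$ is ejected from a radius $R\leq R_1$ on $[a,b]$ and $\delta(b)>0$, then $D(t)>R_1$ for all $t\in[b,T_+)$, and $T_+<+\infty$.
\end{prop}

We deduce this from a blow-up criterion.

\begin{lemma}\label{L:blowup}
Let $u_0\in\HH_\eps$. Assume that $\delta(t_0)>0$ and $\II(t_0)<-C_2A\eps$ at some time $t_0$. Then $D(t)\geq|\II(t_0)|/C_2$ on $[t_0,T_+)$, and $T_+<+\infty$.
\end{lemma}

\begin{proof}
Let $r=|\II(t_0)|/C_2>A\eps$. By \eqref{Ibound}, $D(t_0)\geq r$. On any interval $[t_0,t]$ on which $D>A\eps$, the solution is exterior and $\delta>0$. Then $\II$ is nonincreasing by \eqref{Imono}, so that $D\geq r$ by \eqref{Ibound}. By continuity, these properties hold on all of $[t_0,T_+)$.

Let $c_3=c_2/C_2^2$. By \eqref{Imono} and \eqref{Ibound},
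$$
-\II(t)\geq G(t):=|\II(t_0)|+c_3\int_{t_0}^t\II(s)^2\,ds .
$$
Hence $G'\geq c_3G^2$ and $G(t_0)>0$, which forces $T_+-t_0\leq1/(c_3G(t_0))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:plus}]
By \eqref{loc1}, $\int_a^bD\geq D_0/C_1-R$. Since $\delta>0$ on $[a,b]$, Proposition \ref{P:virial} yields
$$
\II(b)\leq C_2R-c_2\Big(\frac{D_0}{C_1}-R\Big).
$$
Choose $R_1<D_0$ such that $(2C_2+c_2)R_1<c_2D_0/C_1$. Then $\II(b)<-C_2R_1\leq-C_2A\eps$, and Lemma \ref{L:blowup} applies with $t_0=b$.
\end{proof}

\section{Ejection in the case $\|\nabla u\|_2<\|\nabla Q\|_2$}\label{S:minus}

\begin{prop}\label{P:minus}
There is $R_2\in(0,D_0)$ with the following property. If a solution $u$ is ejected from a radius $R\leq R_2$ on $[a,b]$ and $\delta(b)<0$, then $u$ scatters forward in time and $D(t)>R_2$ for all $t\geq b$.
\end{prop}

\begin{proof}
Suppose not. Translating in time, we find for all large $n$ a solution $u_n$ in $\HH_{\eps_n}$, ejected from a radius $\tilde R_n\leq1/n$ on $[a_n,0]$, with $\delta(u_n(0))<0$, and such that
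\begin{equation}\label{absurd}
\text{$u_n$ does not scatter forward, or $D(u_n(t_n))\leq1/n$ for some $t_n\geq0$.}
\end{equation}
Note that $\eps_n\leq\tilde R_n/A\to0$.

\medskip
\noindent\emph{Step 1. A weak limit.} By \eqref{loc1} and Gronwall's lemma, $D_0\leq C_1\tilde R_ne^{C_1|a_n|}$. Hence $a_n\to-\infty$. By \eqref{loc2},
\begin{equation}\label{intD}
\int_{a_n}^0D(u_n(t))\,dt\leq2C_1D_0 .
\end{equation}
Let $y_n(t)$ be the translation parameter of $u_n(t)$ in \eqref{decomp}. Translating in space, we may assume $y_n(0)=0$. By Lemma \ref{L:local} and \eqref{intD}, $y_n$ is bounded on $[a_n,0]$, uniformly in $n$.

On $[a_n,0]$, $u_n$ is uniformly bounded in $H^1$, and so $\partial_tu_n$ is uniformly bounded in $H^{-1}$. By the Arzel\`a--Ascoli theorem, a subsequence satisfies $u_n(t)\rightharpoonup v(t)$ weakly in $H^1$ for every $t\leq0$. By the Rellich theorem, $v\in L^\infty((-\infty,0];H^1)$ solves the equation in the sense of distributions. By uniqueness (\S\ref{SS:CP}), $v$ is the solution of \eqref{NLS} with data $v(0)$. In particular, its mass and energy are conserved.

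\medskip
\noindent\emph{Step 2. The limit is a threshold solution.} Fix $t\leq0$. Since $y_n(t)$ is bounded, every subsequence has a further subsequence along which the phase factor and the translation parameter in \eqref{decomp} converge. By weak lower semicontinuity of the norm,
$$
D(v(t))\leq C\liminf_{n\to\infty}D(u_n(t)).
$$
Fatou's lemma and \eqref{intD} give $\int_{-\infty}^0D(v(t))\,dt<\infty$. Thus $D(v(s_k))\to0$ for some sequence $s_k\to-\infty$. It follows that
$$
M[v]=M[Q],\qquad E[v]=E[Q],
$$
and that $v$ does not scatter backward in time.

\medskip
\noindent\emph{Step 3. Strong convergence.} Since $M[u_n]=M[v]$, we have $u_n(0)\to v(0)$ strongly in $L^2$, and by interpolation in $L^{p+1}$. As $E[u_n]\leq E[v]+\eps_n^2$, we get $\limsup\|\nabla u_n(0)\|_2\leq\|\nabla v(0)\|_2$. Hence $u_n(0)\to v(0)$ strongly in $H^1$. By \eqref{exterior}, $\delta(v(0))\leq-D_0/(2C_0)<0$.

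Theorem \ref{T:known}(a) now shows that $v$ scatters in at least one time direction. By Step 2, it scatters forward.

\medskip
\noindent\emph{Step 4. Conclusion.} By Lemma \ref{L:stability}, for large $n$ the solution $u_n$ scatters forward in time and $\|u_n\|_S\leq B'$, with $B'$ independent of $n$. So the second alternative in \eqref{absurd} holds. Let $T>0$. By continuous dependence near $e^{it}Q$, and invariance under translations and phase rotations, we have $\|u_n(t)\|_{p+1}\geq\frac12\|Q\|_{p+1}$ on $[t_n,t_n+T]$ for large $n$. Therefore $B'\geq\frac12T^{1/q}\|Q\|_{p+1}$ for every $T$, a contradiction.
\end{proof}

\section{Proof of the classification results}\label{S:proofs}

\subsection{The one-pass theorem}
We prove Theorem \ref{T:onepass} with $A$ given by \eqref{defA}, $R_*=\min(R_1,R_2)$ and $C_*=C_1(1+2C_1)$. Let $(a,b)$ be a connected component of the open set $\{t\in(t_1,T_+):D(t)>R\}$. Then $D(a)=R$, and $u(t)$ is exterior on $[a,b)$, so that $\delta(t)$ has a constant sign there.

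Suppose first that $D$ takes the value $D_0$ in $(a,b)$, and let $b'$ be the first time at which it does. Then $u$ is ejected from radius $R$ on $[a,b']$. By Propositions \ref{P:plus} and \ref{P:minus}, $D>R_*\geq R$ on $[b',T_+)$, so that $b=T_+$. Moreover, $u$ blows up if $\delta>0$ on $(a,b)$, and scatters if $\delta<0$.

Suppose next that $D<D_0$ on $(a,b)$. Then \eqref{loc2} gives $R(t-a)\leq2C_1D_0$ for $t\in(a,b)$, so $b$ is finite. Since $u$ is bounded in $H^1$ on $(a,b)$, we have $b<T_+$, and so $D(b)=R$. By \eqref{loc1} and \eqref{loc2}, $D\leq C_*R$ on $[a,b]$.

If there is a component $(a,T_+)$ of the first kind, then alternative (b) holds with $t_2=a$. Otherwise $D\leq C_*R$ on $[t_1,T_+)$. Then $T_+=+\infty$, and (a) holds. \qed

\begin{remark}
It follows that the blow-up of $Q^+$ is stable under all small $H^1$ perturbations. Indeed, for $v(t)=\overline{Q^+(-t)}$ there are times $t_1<t_3$ with $D(t_1)<R_*$, $D(t_3)>C_*R_*$ and $\delta(t_3)>0$. A solution with data close to $v(0)$, once rescaled to have the mass of $Q$, lies in $\HH_{R_*/A}$ and satisfies the same strict inequalities. It blows up by Theorem \ref{T:onepass}.
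\end{remark}

\subsection{The trichotomy}
We prove Theorem \ref{T:trichotomy} with $C=C_*A$. Take $\eps_0<R_*/A$ so small that $D(f)\leq2C_*A\eps_0$ implies $\|f\|_{p+1}\geq\frac12\|Q\|_{p+1}$. The three behaviors are then mutually exclusive. Assume that $T_+=+\infty$ and that $u$ does not scatter forward in time. We claim that
\begin{equation}\label{liminf}
\liminf_{t\to+\infty}D(t)\leq A\eps .
\end{equation}
If not, there are $r>A\eps$ and $t_0$ such that $D(t)\geq r$ for $t\geq t_0$. By \eqref{exterior}, $\delta(t)$ has a constant sign for $t\geq t_0$, and $|\delta(t)|\geq r/(2C_0)$. If $\delta<0$, then \eqref{GN} and Proposition \ref{P:criterion} show that $u$ scatters. If $\delta>0$, then $\II(t)\to-\infty$ by \eqref{Imono}, and $T_+<+\infty$ by Lemma \ref{L:blowup}. Both cases are excluded, which proves \eqref{liminf}.

Let $R\in(A\eps,R_*]$. By \eqref{liminf}, $D(t_1)\leq R$ for some $t_1$. Alternative (b) of Theorem \ref{T:onepass} is excluded, so $D(t)\leq C_*R$ for $t\geq t_1$. Letting $R$ decrease to $A\eps$, we see that $u$ is trapped. Negative times follow by time reversal.

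It remains to exhibit the nine combinations for $\eps>0$. The solution with data $\lambda^{d/2}Q(\lambda x)$ scatters in both directions if $\lambda$ is small. If $\lambda$ is large, it has negative energy and finite variance, and blows up in both directions. The solutions $e^{it}Q$ and $Q^\pm$, and the time reversals of $Q^\pm$, give the five combinations that involve trapping. Finally, $e^{i\omega|x|^2}Q$ belongs to $\HH_\eps$ for small real $\omega$. It is proved in \cite{DR15} that for $\omega>0$ the corresponding solution scatters forward and blows up backward in time, and that the reverse holds for $\omega<0$. \qed

\subsection{Threshold solutions}
We prove Theorem \ref{T:threshold}. After rescaling, $M[u]=M[Q]$, $E[u]=E[Q]$ and $\delta(0)>0$. If $\delta$ vanished at some time, then \eqref{var1} with $\eps=0$ and uniqueness would give $u=e^{it+i\theta}Q(\cdot-y)$, which contradicts $\delta(0)>0$. Hence $\delta(t)>0$ for all $t$. By conservation of energy $\|u(t)\|_{p+1}>\|Q\|_{p+1}$, so $u$ does not scatter.

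Assume that $u$ does not blow up in both directions. Reversing time if necessary, we have $T_+=+\infty$. Theorem \ref{T:trichotomy} with $\eps=0$ gives $D(t)\to0$ as $t\to+\infty$. In particular, $u$ is bounded in $H^1$ for $t\geq0$. By Theorem \ref{T:known}(d), $u=Q^+$ up to the symmetries. \qed

\begin{remark}
Letting $b\to+\infty$ in \eqref{Imono}, we obtain $c_2\int_t^\infty D\leq\II(t)\leq C_2D(t)$. Thus $\int_t^\infty\delta$ decays exponentially. When $d=p=3$, one can therefore conclude directly from Lemma 4.4 and Section 7 of \cite{DR10}, without Theorem \ref{T:known}(d).
\end{remark}

\subsection{Asymptotics in the 3d cubic case}
We prove Corollary \ref{C:resolution}. By \cite[Theorem 1.1]{Be}, the stated decomposition holds for every solution $u\in L^\infty([0,\infty);\dot H^{1/2})$ which satisfies two conditions. The first is that its $\dot H^{1/2}$ distance to the family $\{e^{i(\vartheta+\xi\cdot x)}\lambda Q(\lambda(x-y))\}$ stays sufficiently small for $t\geq0$. The second is that
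$$
\sup_{t\geq0}\ \inf_{\theta,y}\big\|u(t)-e^{i\theta}u(\cdot+y,0)\big\|_{\dot H^{1/2}}<2\|Q\|_{\dot H^{1/2}} .
$$
If $u$ is forward global and does not scatter, it is trapped by Theorem \ref{T:trichotomy}. After a translation in time, both quantities are then $O(\eps_0)$, and the corollary follows. \qed

\smallskip
Beceanu's theorem relies on spectral information whose verification is partly computer-assisted. It is not used in Theorems \ref{T:threshold}--\ref{T:onepass}.

\appendix

\section{Properties of the weight}\label{A:weight}

We prove Lemma \ref{L:weight}, following \cite{Ya,LY} with some shortcuts. The density $\rho$ is continuous and tends to $0$ at infinity. We have
$$
U_r(z)\leq\frac{2\|\rho\|_1}{|r|},\qquad U_r(z)\leq\sup_{|z'-z|\leq|r|}\rho(z'),
$$
so $\rho^*$ is bounded and tends to $0$ at infinity. It is positive because $\rho\not\equiv0$.

\medskip
\noindent\emph{Step 1. A single level.} Fix $\lambda>0$. Choose $\Psi$ with $\Psi'(z)=\lambda z-m(z)$. Let $\Gamma$ be the convex envelope of $\Psi$, and let $\mu=\Psi-\Gamma\geq0$. We have $\mu(z)=0$ if and only if the tangent to $\Psi$ at $z$ lies below $\Psi$. By Taylor's formula,
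$$
\Psi(z+r)-\Psi(z)-r\Psi'(z)=\frac{r^2}2\big(\lambda-U_r(z)\big).
$$
Hence $\{\mu>0\}=\{\rho^*>\lambda\}$, which is a bounded open set.

On $\{\mu=0\}$, the function $\Gamma$ is differentiable and $\Gamma'=\Psi'$, because $\Gamma$ lies between $\Psi$ and its tangent. On the closure of each component of $\{\mu>0\}$, $\Gamma$ is affine. Since $\Psi'$ is Lipschitz, so is $\Gamma'$. Moreover $\Gamma''=0$ on $\{\mu>0\}$, and $\Gamma''=\lambda-\rho$ almost everywhere on $\{\mu=0\}$. Thus $m+\mu'=\lambda z-\Gamma'$ has derivative $\lambda w_\lambda$, and it tends to $0$ at $-\infty$. In other words,
\begin{equation}\label{Xlambda}
X_\lambda(z):=\int_{-\infty}^zw_\lambda=\frac{m(z)+\mu'(z)}{\lambda}.
\end{equation}
Since $\rho\leq\rho^*$, we have $0\leq w_\lambda\leq1$. Since $\mu$ has compact support, $0\leq X_\lambda\leq\|\rho\|_1/\lambda$. Averaging in $\lambda$ gives (a).

\medskip
\noindent\emph{Step 2. Monotonicity.} As $w_\lambda=1$ wherever $\mu>0$,
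$$
\int\mu'\,(\tilde X_\lambda-X_\lambda)=\int\mu\,(1-\tilde w_\lambda)\geq0 .
$$
Add the same inequality with the two densities exchanged. By \eqref{Xlambda},
$$
\lambda\|\tilde X_\lambda-X_\lambda\|_2^2\leq\int(\tilde m-m)(\tilde X_\lambda-X_\lambda).
$$
The Cauchy--Schwarz inequality and averaging in $\lambda$ give (c).

\medskip
\noindent\emph{Step 3. Regularity of $\rho^*$.} Let $g=\sqrt\rho$, and let $H$ be the uncentered Hardy--Littlewood maximal function of $|g'|$, so that $\|H\|_2\leq C\|g'\|_2$. For $r\neq0$, set $\bar\rho_r(z)=\int_0^1\rho(z+rs)\,ds$. Integrating by parts,
$$
U_r'=\frac2r\,(\bar\rho_r-\rho)=\frac2r\big(\sqrt{\bar\rho_r}-g\big)\big(\sqrt{\bar\rho_r}+g\big).
$$
We have $\bar\rho_r\leq2U_{2r}\leq2\rho^*$, and
$$
\big|\sqrt{\bar\rho_r(z)}-g(z)\big|\leq\sup_{0\leq s\leq1}|g(z+rs)-g(z)|\leq|r|H(z).
$$
Hence $|U_r'|\leq5\sqrt{\rho^*}H$ for all $r\neq0$. The right-hand side belongs to $L^2$ and does not depend on $r$. Since $\rho^*=\sup_{r\neq0}U_r$, it follows that $\rho^*$ is locally absolutely continuous, with
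\begin{equation}\label{maxder}
|(\rho^*)'|\leq5\sqrt{\rho^*}\,H\quad\text{almost everywhere.}
\end{equation}

\medskip
\noindent\emph{Step 4. The averaged slope.} Let $\tau=\min\{\kappa,\max\{\rho^*,\kappa_0\}\}$. Computing the integral in \eqref{defX}, we find
$$
Lw=\log\frac\tau{\kappa_0}+\rho\Big(\frac1\tau-\frac1\kappa\Big),\qquad
Lw'=\Big(1-\frac\rho\tau\Big)\frac{\tau'}\tau+\rho'\Big(\frac1\tau-\frac1\kappa\Big).
$$
The derivative $\tau'$ vanishes almost everywhere outside $\{\kappa_0<\rho^*<\kappa\}$, and on this set $\tau=\rho^*\geq\rho$. Also, $0\leq\frac1\tau-\frac1\kappa\leq1/\max\{\rho^*,\kappa_0\}$ everywhere. By \eqref{maxder} and $|\rho'|\leq2\sqrt{\rho^*}|g'|$,
$$
L|w'|\leq\frac{\sqrt{\rho^*}\,\big(5H+2|g'|\big)}{\max\{\rho^*,\kappa_0\}} .
$$
This shows that $w'\in L^2$ and that $L\sqrt{\rho^*}|w'|\leq5H+2|g'|$, which proves (b). \qed

\begin{thebibliography}{99}

\bibitem{Be} M. Beceanu, \emph{A critical center-stable manifold for Schr\"odinger's equation in three dimensions}, Comm. Pure Appl. Math. 65 (2012); arXiv:0909.1180.

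\bibitem{CFR} L. Campos, L. G. Farah and S. Roudenko, \emph{Threshold solutions for the nonlinear Schr\"odinger equation}, Rev. Mat. Iberoam. 38 (2022); arXiv:2010.14434.

\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes in Mathematics 10, AMS, 2003.

\bibitem{CW} T. Cazenave and F. B. Weissler, \emph{Rapidly decaying solutions of the nonlinear Schr\"odinger equation}, Comm. Math. Phys. 147 (1992).

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007).

\bibitem{DHR} T. Duyckaerts, J. Holmer and S. Roudenko, \emph{Scattering for the non-radial 3D cubic nonlinear Schr\"odinger equation}, Math. Res. Lett. 15 (2008).

\bibitem{DM09} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. 18 (2009).

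\bibitem{DM09b} T. Duyckaerts and F. Merle, \emph{Scattering norm estimate near the threshold for energy-critical focusing semilinear wave equation}, Indiana Univ. Math. J. 58 (2009).

\bibitem{DR10} T. Duyckaerts and S. Roudenko, \emph{Threshold solutions for the focusing 3D cubic Schr\"odinger equation}, Rev. Mat. Iberoam. 26 (2010).

\bibitem{DR15} T. Duyckaerts and S. Roudenko, \emph{Going beyond the threshold: scattering and blow-up in the focusing NLS equation}, Comm. Math. Phys. 334 (2015); arXiv:1409.4821.

\bibitem{FXC} D. Fang, J. Xie and T. Cazenave, \emph{Scattering for the focusing energy-subcritical nonlinear Schr\"odinger equation}, Sci. China Math. 54 (2011); arXiv:1101.3058.

\bibitem{Gl} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977).

\bibitem{GI} S. Gustafson and T. Inui, \emph{Blow-up or grow-up for the threshold solutions to the nonlinear Schr\"odinger equation}, Dyn. Partial Differ. Equ. 20 (2023); arXiv:2209.04767.

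\bibitem{HR08} J. Holmer and S. Roudenko, \emph{A sharp condition for scattering of the radial 3D cubic nonlinear Schr\"odinger equation}, Comm. Math. Phys. 282 (2008).

\bibitem{HR10} J. Holmer and S. Roudenko, \emph{Divergence of infinite-variance nonradial solutions to the 3D NLS equation}, Comm. Partial Differential Equations 35 (2010); arXiv:0906.0203.

\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\RR^n$}, Arch. Rational Mech. Anal. 105 (1989).

\bibitem{Li} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, II}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

\bibitem{LY} B. Liu and B. Yang, \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, preprint (2026), arXiv:2612.14554.

\bibitem{NS} K. Nakanishi and W. Schlag, \emph{Global dynamics above the ground state energy for the cubic NLS equation in 3D}, Calc. Var. Partial Differential Equations 44 (2012); arXiv:1007.4025.

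\bibitem{NSKG} K. Nakanishi and W. Schlag, \emph{Global dynamics above the ground state for the nonlinear Klein--Gordon equation without a radial assumption}, Arch. Ration. Mech. Anal. 203 (2012); arXiv:1011.0132.

\bibitem{OT} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations 92 (1991).

\bibitem{We83} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).

\bibitem{We85} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985).

\bibitem{Ya} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, preprint (2026), arXiv:2611.40675.

\end{thebibliography}

\end{document}
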